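\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assD}{Assumption D}
\newtheorem*{assA}{Assumption A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
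\newcommand{\cW}{\mathcal{W}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{D}

\title[The Kato square root estimate for quasilinear operators]{The Kato square root estimate\\ for quasilinear operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the Kato square root estimate for quasilinear elliptic systems $-\Div a(x,\nabla u)$ without variational structure, on $\R^n$ and, under nonlinear Robin boundary conditions, on bounded locally uniform domains. The field $a$ is measurable in $x$. In the gradient variable it is strongly monotone, Lipschitz, and of Besov class $\dot{\mathrm B}^1_{\infty,1}$, with no smallness required. The Besov condition is sharp: for every $q>1$ the estimate fails in the class $\dot{\mathrm B}^1_{\infty,q}$, even for fields that are smooth in the gradient variable and arbitrarily close to the identity.
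\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the square root of quasilinear elliptic operators $Lu=-\Div a(x,\nabla u)$. In the linear case $a(x,\xi)=A(x)\xi$, the estimate
\begin{equation}\label{eq:kato}
\|\sqrt L u\|_{\L^2(\R^n)}\approx\|\nabla u\|_{\L^2(\R^n)},
\end{equation}
which originates in Kato's work~\cite{Kato}, was obtained in~\cite{AHLMT}, and for systems in~\cite{AHMT}. It has since been carried over to first-order systems~\cite{AKM}, to mixed boundary conditions on rough domains~\cite{BEH}, to parabolic operators~\cite{AEN}, and recently to Robin boundary conditions~\cite{BR} and to fractional and kinetic operators~\cite{Haardt,Nystrom}. See~\cite{Auscher} for a survey. All these results concern linear operators.

The estimate~\eqref{eq:kato} has a natural meaning without linearity. Barbu~\cite{Barbu} defined the square root of a monotone operator $L$ by
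\begin{equation}\label{eq:ext}
\sqrt Lu=-\partial_tU(0),\qquad\text{where}\quad\partial_t^2U=LU\ \text{ for }t>0,\quad U(0)=u.
\end{equation}
Then~\eqref{eq:kato} is a Rellich inequality, comparing the normal and the tangential derivatives of solutions in a half-space. If $a=\nabla_\xi F$ and $F(x,0)=0$, multiplication of the equation by $\partial_tU$ gives $\frac12\|\sqrt Lu\|^2=\int F(x,\nabla u)\d x$, see Brezis~\cite{Brezis}. This is the nonlinear counterpart of the self-adjoint case, in which Kato's problem is trivial. We are not aware of an earlier result for nonlinear fields $a$ that are not gradients and are merely measurable in $x$.

We prove~\eqref{eq:kato} for all strongly monotone Lipschitz fields whose second modulus of smoothness $\omega$ in the gradient variable satisfies
\[
\int_0^\infty\frac{\omega(\delta)}{\delta}\,\frac{\mathrm d\delta}{\delta}<\infty .
\]
This is Theorem~\ref{thm:main}. It also covers the nonlinear Robin condition $a(x,\nabla u)\nu+b(x,u)=0$ in the geometric setting of Bechtel and Ros\'en~\cite{BR}. For pointwise elliptic coefficients, their theorem is the case in which $a$ and $b$ are linear. As a consequence, the flow $\partial_tu+Lu=0$ obeys, up to constants, the energy law of a gradient flow, although it is not one (Corollary~\ref{cor:flow}).

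One might expect that ellipticity alone implies~\eqref{eq:kato}, as it does in the linear and in the variational case. Theorem~\ref{thm:counter} shows that it does not, and that $\omega(\delta)/\delta$ cannot be replaced above by any higher power of it. The counterexample is a system. We leave open whether the condition on $\omega$ can be dropped for a single real equation, and we do not treat degenerate operators such as the $p$-Laplacian.

In~\cite{BR} it is pointed out that, of the two standard methods for~\eqref{eq:kato}, only the second-order one seems to apply to Robin conditions. Neither applies here. There is no functional calculus and no adjoint, and the $T(b)$ argument of~\cite{AHLMT} needs a principal part that is linear in the gradient. Linearizing along the flow produces time-dependent coefficients, for which maximal regularity can fail~\cite{Niebel}.

Instead, we show that $\|\sqrt Lu\|^2$ is comparable to a square sum of the distances from $u$ to local solutions of $Lw=0$, and we construct such solutions. There are two main new steps. Lemma~\ref{lem:frames} provides, for any linear elliptic system, a corona decomposition on whose trees the solutions realize all average gradients. It is proved by a continuity method with a uniform step size. Lemma~\ref{lem:refine} uses these linear solutions in a Newton scheme. Accuracy $\delta$ requires about $\delta^{-2}$ corrections, each with an error of about $\omega(\delta)$, and the errors add up in $\ell^2$. This explains the condition on $\omega$. The linear Kato theorem is not used, and is reproved along the way.

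Several ideas are borrowed. Square sums of distances to affine functions are due to Dorronsoro~\cite{Dorronsoro}, and our use of trees follows David and Semmes~\cite{DS}. The passage from small to large perturbations by stopping times is in the spirit of~\cite{David,AHLT}. The Newton scheme resembles Davie's treatment of rough differential equations~\cite{Davie}, and linearization errors are controlled by Meyers' estimate as in nonlinear homogenization~\cite{AFK}. Section~\ref{subsec:qe} is nonlinear interpolation in the sense of~\cite{Tartar,DBrezis}. The logarithm behind the counterexample is akin to the one in the matching theorem of Ajtai, Koml\'os and Tusn\'ady~\cite{AKT}.

\section{Geometry and function spaces}\label{sec:geometry}

Fix $n,m\ge1$. Functions take values in $\R^m$ and their gradients in $\M=\R^{m\times n}$. Complex equations are included by separating real and imaginary parts.

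\begin{assD}
Either $D=\R^n$, or $D\subsetneq\R^n$ is open, $\Gamma\subseteq\partial D$ carries a measure $\sigma$, and the following hold.
\begin{enumerate}
\item[(i)] There is a bounded extension operator $\W^{1,2}(D)\to\W^{1,2}(\R^n)$.
\item[(ii)] The boundary is porous: for some $c>0$, every ball of radius $r\le1$ centered on $\partial D$ contains a ball of radius $cr$ that does not meet $\partial D$.
\item[(iii)] For some $q_0\in[2,\infty)$ and $\kappa\in(0,1)$, the trace operator $\gamma$ onto $\Gamma$ satisfies $\|\gamma u\|_{\L^{q_0}(\Gamma)}\lesssim\|u\|_{\L^2(D)}^{1-\kappa}\|u\|_{\W^{1,2}(D)}^{\kappa}$.
\end{enumerate}
\end{assD}

These properties hold if $n\ge2$, $D$ is bounded and locally uniform, $\Gamma$ is a $d$-set with $n-2<d<n$, $\sigma=\mathcal H^d$, and $2\le q_0<2d/(n-2)$. See~\cite[Secs.~2 and 5.4]{BR}.

Put $H=\L^2(D)$, with norm $\|\cdot\|$, and $V=\W^{1,2}(D)$. Let $T$ be the positive self-adjoint operator with domain $V$ for which $\|Tu\|=\|\nabla u\|$ if $D=\R^n$, and $\|Tu\|=\|u\|_{\W^{1,2}(D)}$ otherwise. For $s\in\R$, let $H^s$ be the completion of $\dom(T^s)$ in the norm $\|u\|_{(s)}=\|T^su\|$.

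\subsection{Dyadic trees}

The letters $P,Q,R,S,W$ denote dyadic cubes in $\R^n$. We write $\ell(Q)$ for the sidelength, $\widehat Q$ for the parent and $cQ$ for concentric dilates. Note that $5Q\subseteq3\widehat Q$. For a set $E$ and a family $\cT$ of cubes, put
\[
[F]_{E,p}=\Bigl(\fint_E|F|^p\Bigr)^{1/p},\qquad[F]_E=[F]_{E,2},\qquad\|c_Q\|_\cT^2=\sum_{Q\in\cT}c_Q^2|Q|.
\]

A \emph{tree} is a finite family of dyadic cubes with a largest element, its \emph{top}, which contains the parent of each of its other elements. The top of $\cT$ is called $R$ and the top of $\cS$ is called $S$.

We often partition a tree $\cT$ by a \emph{stopping rule}. Take a maximal cube $S\in\cT$ that has not yet been assigned. Its tree consists of $S$ and of those $Q\in\cT$ inside $S$ for which all cubes $Q'$ with $Q\subseteq Q'\subsetneq S$ obey the rule. Then repeat. The rule may depend on $S$. Every top other than $R$ violates the rule of the tree that contains its parent.

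By the weak type bound for the maximal function, there is a dimensional constant $C_0\ge1$ such that
\begin{equation}\label{eq:stop}
[F]_{3S}\le c\quad\Longrightarrow\quad\Bigl|\bigcup\{Q\subseteq S:[F]_{3Q}>C_0c\}\Bigr|\le\tfrac14|S|.
\end{equation}

\begin{lemma}[Layers]\label{lem:layers}
Let $c_Q\ge0$ for $Q\in\cT$, with $c_R>0$, and put $c^*=\max_{Q\in\cT}c_Q\ind_Q$. Then $\cT$ splits into trees $\cS$, each with a power of two $\delta_S\le2\|c^*\|_\infty$, such that $c_Q\le\delta_S$ on $\cS$ and $\sum_\cS\delta_S^2|S|\lesssim\int(c^*)^2$.
\end{lemma}

\begin{proof}
Let $\delta_Q$ be the least power of two that dominates $c_{Q'}$ for all $Q\subseteq Q'\subseteq R$, and use the rule $\delta_Q=\delta_S$. The tops containing a point $x$ have distinct values $\delta_S\le2c^*(x)$.
\end{proof}

\subsection{Flatness}

For $f\in\W^{1,2}(3Q)$, define the slope, the size and the flatness of $f$ at $Q$ by
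\begin{gather*}
s_Q(f)=\fint_Q\nabla f,\qquad N_Q(f)=\ell(Q)^{-1}\inf_{c\in\R^m}[f-c]_{3Q},\\
\alpha_Q(f)=N_Q\bigl(f-s_Q(f)x\bigr)+\max_{\widehat P=Q}|s_P(f)-s_Q(f)|.
\end{gather*}
The last two are seminorms, and $N_Q(f)$ makes sense for $f\in\L^2(3Q)$. We have $N_Q(f)\lesssim\alpha_Q(f)+|s_Q(f)|$ and $N_Q(f)\lesssim N_{\widehat Q}(f)$. By the Sobolev--Poincar\'e inequality,
\begin{equation}\label{eq:SP}
N_Q(f)\lesssim[\nabla f]_{3Q,p_0}\quad\text{for some }p_0<2.
\end{equation}

\begin{lemma}[Dorronsoro estimate]\label{lem:dorr}
If $f\in\W^{1,2}(3S)$, then
\[
\sum_{Q\subseteq S}\alpha_Q(f)^2|Q|\lesssim\int_{3S}|\nabla f|^2 .
\]
Moreover, for any tree $\cS$ with top $S$ and any disjoint cubes $P$ with $\widehat P\in\cS$,
\begin{equation}\label{eq:jump}
\sum_P|s_P(f)-s_S(f)|^2|P|\le\|\alpha_Q(f)\|_\cS^2.
\end{equation}
\end{lemma}

\begin{proof}
Subtract a constant and extend $f$ to $\R^n$ with comparable Dirichlet integral. Let $t=\ell(Q)$. Poincar\'e's inequality gives $\alpha_Q(g)\lesssim t[\nabla^2g]_{3Q}$. The divergence theorem and the trace inequality give $\alpha_Q(g)^2\lesssim t^{-2}[g]_{3Q}^2+t^{-1}[g]_{3Q}[\nabla g]_{3Q}$. Hence the Littlewood--Paley piece $g$ of $f$ at frequency $2^i$ satisfies
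\[
\sum_{\ell(Q)=2^{-j}}\alpha_Q(g)^2|Q|\lesssim2^{-|i-j|}\|\nabla g\|_{\L^2}^2,
\]
and the first claim follows from Young's inequality. For~\eqref{eq:jump}, add the dyadic martingale differences of $\nabla f$ that belong to the cubes of $\cS$. They are orthogonal, and the mean of their sum over $P$ is $s_P(f)-s_S(f)$.
\end{proof}

\section{Quasilinear operators with Robin boundary conditions}\label{sec:operators}

\begin{assA}
The field $a\colon\R^n\times\M\to\M$ is measurable in $x$, $a(x,0)=0$, and for some $0<\lambda\le1\le\Lambda$ and all $x,\xi,\zeta$,
\begin{equation}\label{eq:E}\tag{E}
\begin{aligned}
(a(x,\xi)-a(x,\zeta))\cdot(\xi-\zeta)&\ge\lambda|\xi-\zeta|^2,\\
|a(x,\xi)-a(x,\zeta)|&\le\Lambda|\xi-\zeta|.
\end{aligned}
\end{equation}
Moreover, $\omega(\delta)=\sup_{x,\xi,|h|\le\delta}|a(x,\xi+h)-2a(x,\xi)+a(x,\xi-h)|$ satisfies
\begin{equation}\label{eq:B}\tag{B}
\int_0^\infty\frac{\omega(\delta)}\delta\,\frac{\mathrm d\delta}\delta<\infty.
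\end{equation}
\end{assA}

A field given only on $D$ is extended by $a(x,\xi)=\xi$. We usually drop the variable $x$.

\begin{example}
Linear fields have $\omega=0$. Condition~\eqref{eq:B} holds if, uniformly in $x$, the derivative $\partial_\xi a$ is H\"older continuous and $a$ differs from a linear field by a H\"older continuous one of exponent less than one. This covers Carreau type laws $a(x,\xi)=A(x)\xi+(1+|\xi|^2)^{-r}A'(x)\xi$, with $r>0$ and bounded measurable, non-symmetric $A$ and $A'$, whenever~\eqref{eq:E} holds.
\end{example}

If $D\ne\R^n$, let $b\colon\Gamma\times\R^m\to\R^m$ be measurable in $x$, with $b(x,0)=0$ and $|b(x,y)-b(x,z)|\le b_0(x)|y-z|$ for some $b_0\in\L^{q_0/(q_0-2)}(\Gamma)$. Define
\[
\langle Lu,v\rangle=\int_Da(\nabla u)\cdot\nabla v\d x+\int_\Gamma b(\gamma u)\cdot\gamma v\d\sigma\qquad(u,v\in V),
\]
where the last term is absent if $D=\R^n$. Then $L$ extends to a Lipschitz map $H^1\to H^{-1}$, and $L0=0$. We assume the G\aa rding inequality
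\begin{equation}\label{eq:G}\tag{G}
\langle Lu-Lv,u-v\rangle\ge\lambda\|T(u-v)\|^2\qquad(u,v\in V),
\end{equation}
which follows from~\eqref{eq:E} if $D=\R^n$.

We use~\eqref{eq:ext} in its variational form. Let $\cE$ be the completion of $\mathrm C_c^\infty([0,\infty);V)$ in the norm given by $\|U\|_\cE^2=\int_0^\infty\|U'\|^2+\|TU\|^2\d t$. The trace $U\mapsto U(0)$ maps $\cE$ onto $H^{1/2}$, and $\|U(0)\|_{(1/2)}\le\|U\|_\cE$.

\begin{definition}[Square root]
For $u\in H^{1/2}$, the Browder--Minty theorem gives a unique $U\in\cE$ with $U(0)=u$ and a unique $\sqrt Lu\in H^{-1/2}$ such that
\begin{equation}\label{eq:weak}
\int_0^\infty\langle U',\Psi'\rangle+\langle LU,\Psi\rangle\d t=\langle\sqrt Lu,\Psi(0)\rangle\qquad(\Psi\in\cE).
\end{equation}
We put $\dom(\sqrt L)=\{u\in H\cap H^{1/2}:\sqrt Lu\in H\}$.
\end{definition}

By~\eqref{eq:G}, the map $\sqrt L\colon H^{1/2}\to H^{-1/2}$ is Lipschitz. For linear $L$, the function $U$ is the Poisson extension of $u$, and we recover the maximal accretive square root.

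\begin{theorem}[Kato square root property for quasilinear operators]\label{thm:main}
Suppose that Assumptions~D and~A and the inequality~\eqref{eq:G} hold. Then $\dom(\sqrt L)=\W^{1,2}(D)$, and for $u$ in this space
\[
\|\sqrt Lu\|_{\L^2(D)}\approx\begin{cases}\|\nabla u\|_{\L^2(\R^n)}&\text{if }D=\R^n,\\ \|u\|_{\W^{1,2}(D)}&\text{otherwise}.\end{cases}
\]
The constants depend on $a$ and $b$ only through $\lambda$, $\Lambda$, $\omega$ and the norm of $b_0$.
\end{theorem}

\begin{corollary}[Maximal regularity]\label{cor:flow}
Under the same assumptions, let $u$ be the variational solution of $u'+Lu=0$ with $u(0)=f\in H$. Then $u'\in\L^2(0,\infty;H)$ if and only if $f\in V$. In this case
\[
\int_0^\infty\|u'(t)\|^2\d t\approx\sup_{t\ge0}\|Tu(t)\|^2\approx\|Tf\|^2 .
\]
\end{corollary}

\begin{theorem}[Sharpness]\label{thm:counter}
Let $D=\R^n$, $q>1$ and $0<\lambda<1<\Lambda$. If $m$ is large in terms of $q$, there is a field $a$ with $a(x,0)=0$ that satisfies~\eqref{eq:E} and
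\[
\int_0^\infty\Bigl(\frac{\omega(\delta)}\delta\Bigr)^q\,\frac{\mathrm d\delta}\delta<\infty,
\]
but for which $\W^{1,2}(\R^n)\not\subseteq\dom(\sqrt L)$. Each derivative $\partial_\xi^ka$, $k\ge1$, is bounded.
\end{theorem}

Until Section~\ref{sec:counter}, the hypotheses of Theorem~\ref{thm:main} are in force.

\subsection{Local estimates}

A \emph{solution} in a cube $E$ is a function $w\in\W^{1,2}(E)$ with $\Div a(\nabla w)=0$ in $E$. Constants are solutions, and the Dirichlet problem is uniquely solvable. We call a measurable matrix field $B$ \emph{elliptic} if $B(x)\xi$ satisfies~\eqref{eq:E}, and then speak of \emph{$B$-solutions}. If $B$ is given only on a cube, we extend it by the identity. We shall see below that $a$ is of class $\mathrm C^1$ in $\xi$. Hence
\begin{equation}\label{eq:secant}
a(F+G)-a(F)=BG,\qquad\text{where }B=\int_0^1\partial_\xi a(F+\tau G)\d\tau\text{ is elliptic}.
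\end{equation}
In particular, the difference of two solutions is a $B$-solution for some elliptic $B$.

We use Caccioppoli's inequality and the interior and global Meyers estimates for systems, see~\cite{Meyers} and~\cite[Ch.~6]{Giusti}. They provide $p\in(2,3]$, depending only on $n,m,\lambda,\Lambda$, with the following properties. If $B$ is elliptic and $y$ is a $B$-solution in $3\widehat Q$, then
\begin{equation}\label{eq:M1}
[\nabla y]_{3Q,p}\lesssim N_{\widehat Q}(y).
\end{equation}
If $r\in\W^{1,2}_0(3Q)$ and $\Div B\nabla r=\Div F$ in $3Q$, then
\begin{equation}\label{eq:M2}
[\nabla r]_{3Q}\lesssim[F]_{3Q},\qquad[\nabla r]_{3Q,p}\lesssim[F]_{3Q,p}.
\end{equation}
We fix $p$ and put $\theta=p/2-1$.

\subsection{Linearization}

Let $\delta_k=2^{-k}$ for $k\in\Z$. Let $a_k$ be the mollification of $a$ in $\xi$ at scale $\delta_k$, with an even non-negative kernel supported in the unit ball. The matrices $A_k=\partial_\xi a_k$ are elliptic.

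\begin{lemma}\label{lem:lin}
There is a summable sequence $(\eps_k)_{k\in\Z}$, determined by $\omega$, such that $2|a-a_k|\le\eps_k\delta_k$ and
\begin{align}
|a(\xi+h)-a(\xi)-A_k(\xi)h|&\le\eps_k\delta_k(1+|h|/\delta_k)^{1+\theta},\label{eq:L1}\\
|A_{k+1}(\xi+h)-A_k(\xi)|&\le\eps_k(1+|h|/\delta_k)^{\theta}.\label{eq:L2}
\end{align}
As $k\to\infty$, $A_k$ converges uniformly to $\partial_\xi a$, which is uniformly continuous in $\xi$, uniformly in $x$. As $k\to-\infty$, it converges uniformly to an elliptic matrix $A_{-\infty}(x)$ independent of $\xi$.
\end{lemma}

\begin{proof}
The numbers $\omega_k=\omega(\delta_k)/\delta_k$ are summable by~\eqref{eq:B}. Since the kernel is even, $2|a-a_k|\le\omega_k\delta_k$ and $|\partial_\xi A_k|\lesssim\omega_k/\delta_k$. Interpolating these bounds for $a_{k+1}-a_k$ gives $|A_{k+1}-A_k|\lesssim\omega_k$. This proves the statements on the limits.

Given $h$, let $l\le k$ be maximal with $|h|\le\delta_l$. Passing through $A_l$, we find
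\[
|A_k(\xi+h)-A_k(\xi)|\lesssim\sum_{i=l}^k\omega_i\lesssim(1+|h|/\delta_k)^\theta\sum_{i\le k}2^{-\theta(k-i)}\omega_i .
\]
Let $\eps_k$ be a large multiple of the last sum. Then~\eqref{eq:L2} follows, and~\eqref{eq:L1} follows by integration in $h$ after replacing $a$ by $a_k$.
\end{proof}

\section{Reduction to a Carleson measure estimate}\label{sec:reduction}

\subsection{Reduction to a quadratic estimate}\label{subsec:qe}

This subsection does not use~\eqref{eq:B}. For $u\in H$ and $j\in\Z$, put
\[
u_j=(1+4^{-j}L)^{-1}u\in V,\qquad e_j=2^j\|u-u_j\|=2^{-j}\|Lu_j\|,\qquad\cQ(u)=\sum_{j\in\Z}e_j^2 .
\]
For $v\in V$, let $\operatorname{res}_j(v)$ be the supremum of $\langle Lv,\varphi\rangle$ over all $\varphi\in V$ with $4^j\|\varphi\|^2+\|T\varphi\|^2\le1$. For $z=u_j-v$, inequality~\eqref{eq:G} gives $4^j\|z\|^2+\lambda\|Tz\|^2\le4^j\langle u-v,z\rangle-\langle Lv,z\rangle$. Hence
\begin{equation}\label{eq:K}
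e_j+\|T(u_j-v)\|\lesssim2^j\|u-v\|+\operatorname{res}_j(v).
\end{equation}
Since $\operatorname{res}_i(u_j)\le2^{j-i}e_j$, we obtain
\begin{equation}\label{eq:K2}
e_j+\|Tu_j\|\lesssim2^j\|u\|,\qquad e_{j+1}+\|T(u_{j+1}-u_j)\|\lesssim e_j,\qquad\cQ(u_j)\lesssim\cQ(u).
\end{equation}
For the last bound, apply~\eqref{eq:K} to $u_j$ at scale $i$, with $v=u_{\min(i,j)}$.

\begin{proposition}\label{prop:qe}
A function $u\in H$ belongs to $\dom(\sqrt L)$ if and only if $\cQ(u)<\infty$. In this case $\|\sqrt Lu\|^2\approx\cQ(u)$.
\end{proposition}

\begin{proof}
\textbf{Step 1}: truncation.

Let $\Pi=\ind_{[1/r,r]}(T)$, where $r\to\infty$. The map $\Pi L$ is Lipschitz on $\Pi H$. Hence a solution $U_\Pi\in\Pi\cE$ of $U_\Pi''=\Pi LU_\Pi$ belongs to $\W^{3,2}(0,\infty;H)$. Applying~\eqref{eq:G} to difference quotients gives
\[
\tfrac12\bigl(\|U_\Pi'\|^2\bigr)''\ge\|U_\Pi''\|^2+\lambda\|TU_\Pi'\|^2 .
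\]
Integration against $1$ and against $t$ yields
\begin{align}
\lambda\|U_\Pi'\|_\cE^2&\le-\langle\Pi LU_\Pi(0),U_\Pi'(0)\rangle,\label{eq:en1}\\
\int_0^\infty t\bigl(\|U_\Pi''\|^2+\|TU_\Pi'\|^2\bigr)\d t&\lesssim\|U_\Pi'(0)\|^2.\label{eq:en2}
\end{align}
We shall use that Galerkin approximations of strongly monotone Lipschitz problems converge in norm.

\textbf{Step 2}: $\cQ(u)\lesssim\|\sqrt Lu\|^2$ for $u\in\dom(\sqrt L)$.

The Galerkin approximations of the Neumann problem~\eqref{eq:weak} satisfy $U_\Pi'(0)=-\Pi\sqrt Lu$. Hence~\eqref{eq:en2} holds for $U$ with $\|\sqrt Lu\|^2$ on the right. For almost every $t\in[2^{-j},2^{1-j}]$ we may take $v=U(t)-tU'(t)$ in~\eqref{eq:K}. Since $u-v=\int_0^tsU''(s)\d s$ and $LU(t)=U''(t)$, this gives
\[
e_j\lesssim\frac1t\int_0^ts\|U''(s)\|\d s+t\|U''(t)\|+t\|TU'(t)\|.
\]
Square, integrate against $\mathrm dt/t$ and use Hardy's inequality.

\textbf{Step 3}: if $v\in V$ and $Lv\in H$, then $\|\sqrt Lv\|_{(1/2)}\lesssim\|Lv\|_{(-1/2)}$.

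Let $v_\Pi\in\Pi H$ solve $v_\Pi+\Pi Lv_\Pi=\Pi(v+Lv)$. Then $v_\Pi\to v$ in $V$. So $\Pi Lv_\Pi\to Lv$ both in $H$ and in $H^{-1}$, and therefore in $H^{-1/2}$. Let $U_\Pi$ be the truncated solution with $U_\Pi(0)=v_\Pi$. By~\eqref{eq:en1} and the trace inequality, $\|U_\Pi'(0)\|_{(1/2)}\lesssim\|\Pi Lv_\Pi\|_{(-1/2)}$. By~\eqref{eq:weak}, $-U_\Pi'(0)\to\sqrt Lv$ weakly in $H^{-1/2}$, and the claim follows.

\textbf{Step 4}: the converse.

Let $\cQ(u)<\infty$. By~\eqref{eq:K2} and interpolation,
\[
\|u_{j+1}-u_j\|_{(1/2)}\lesssim2^{-j/2}e_j,\qquad\|Lu_{j+1}-Lu_j\|_{(-1/2)}\lesssim2^{j/2}e_j,
\]
and $Lu_j\to0$ in $H^{-1/2}$ as $j\to-\infty$. In particular $u\in H^{1/2}$. Step~3 and the Lipschitz continuity of $\sqrt L$ give
\[
2^{-j/2}\|\sqrt Lu_j\|_{(1/2)}+2^{j/2}\|\sqrt Lu-\sqrt Lu_j\|_{(-1/2)}\lesssim\sum_i2^{-|i-j|/2}e_i .
\]
The left-hand side dominates $\|\ind_{[2^j,2^{j+1})}(T)\sqrt Lu\|$. Square and sum over $j$.
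\end{proof}

\subsection{Reduction to approximation by solutions}

\begin{definition}
For $u\in\W^{1,2}(3Q)$, let $\beta_Q(u)$ be the infimum of $N_Q(u-w)$ over all solutions $w$ in $3Q$. Define $\beta_Q^B(u)$ in the same way with $B$-solutions.
\end{definition}

Note that $\beta_Q^B$ is a seminorm, with $\beta^B_Q\le N_Q$ and $\beta_Q^B\lesssim\beta_{\widehat Q}^B$. We always write $v_Q$ for a solution in $3Q$ with
\[
\ell(Q)^{-1}[u-v_Q]_{3Q}\le2\beta_Q(u).
\]
If $\beta_Q(u)=0$, then $u$ is itself a solution by Caccioppoli's inequality, so $v_Q$ exists in all cases.

\begin{lemma}\label{lem:beta}
Let $u\in V$. If $\ell(Q)=2^{-j}$ and $5Q\subseteq D$, then $\beta_Q(u)\lesssim2^j[u-u_j]_{3Q}$. If $D=\R^n$, then $\cQ(u)\approx\sum_Q\beta_Q(u)^2|Q|$.
\end{lemma}

\begin{proof}
Let $w$ be the solution in $3Q$ with the boundary values of $u_j$. Since $-\Div a(\nabla u_j)=4^j(u-u_j)$, testing with $u_j-w$ gives $[\nabla(u_j-w)]_{3Q}\lesssim2^j[u-u_j]_{3Q}$. This proves the first claim, and one half of the second.

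For the other half, let $(\varphi_Q)$ be a smooth partition of unity subordinate to the cubes $2Q$ with $\ell(Q)=2^{-j}$, and put $v=\sum\varphi_Qv_Q$. Caccioppoli's inequality for the functions $v_Q$ shows that $v\in V$. Applied to the differences $v_P-v_Q$, it gives
\[
4^j\|u-v\|^2+\sum_Q\int_{2Q}|\nabla(v-v_Q)|^2\lesssim\sum_{\ell(Q)=2^{-j}}\beta_Q(u)^2|Q|.
\]
As $\langle Lv,\varphi\rangle=\sum_Q\int(a(\nabla v)-a(\nabla v_Q))\cdot\nabla(\varphi_Q\varphi)$, the same bound holds for $\operatorname{res}_j(v)^2$. Now use~\eqref{eq:K}.
\end{proof}

\section{The Carleson measure estimate}\label{sec:carleson}

In this section we prove the following estimate.

\begin{proposition}[Carleson measure estimate]\label{prop:upper}
If $u\in\W^{1,2}(3R)$, then
\[
\sum_{Q\subseteq R}\beta_Q(u)^2|Q|\lesssim\int_{3R}|\nabla u|^2 .
\]
\end{proposition}

Up to and including Lemma~\ref{lem:refine}, constants depend only on $n,m,\lambda,\Lambda$.

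\subsection{Frames for linear systems}

We identify a linear map $\Phi\colon\M\to\W^{1,2}(3Q)$ with the tuple of its values on an orthonormal basis, so that the seminorms above apply to it. Its slope $s_Q(\Phi)$ is the endomorphism $h\mapsto s_Q(\Phi h)$ of $\M$, which we measure in the operator norm.

\begin{definition}
A \emph{$B$-frame} on a tree $\cS$ is a linear map $\Phi$ from $\M$ to the $B$-solutions in $3S$ such that
\[
|s_Q(\Phi)-I|\le\tfrac14\quad\text{and}\quad[\nabla\Phi]_{3Q,p}\le M_0\qquad(Q\in\cS).
\]
The constant $M_0$ is fixed in the next proof.
\end{definition}

\begin{lemma}[Existence of frames]\label{lem:frames}
Let $B$ be elliptic. Every tree $\cT$ splits into trees $\cS$ with $\sum_\cS|S|\lesssim|R|$, each of which is a singleton or carries a $B$-frame.
\end{lemma}

\begin{proof}
For $B=I$, the map $\Phi h=hx$ is a frame on every tree if $M_0\ge\sqrt{mn}$. The segment from $I$ to $B$ consists of elliptic matrices. It therefore suffices to find $\eta>0$ such that the conclusion holds for an elliptic $B'$ whenever $\|B'-B\|_\infty\le\eta$ and $\cT$ carries a $B$-frame $\Phi$. This is then applied a bounded number of times, leaving singletons untouched.

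\textbf{Step 1}: perturbation.

Given a top $S$, let $\Phi'=\Phi+\rho$ consist of $B'$-solutions, with $\rho\in\W_0^{1,2}(3S)$. By~\eqref{eq:M2}, $[\nabla\rho]_{3S}\le C\eta M_0$. Partition $\cT$ by the rule $[\nabla\rho]_{3Q}\le C_0C\eta M_0$. By~\eqref{eq:stop}, the tops have total measure at most $2|R|$. If $\eta M_0$ is small, then on each resulting tree $\cS$ we have $|s_Q(\Phi')-I|\le\frac12$. Lemma~\ref{lem:dorr} gives
\begin{equation}\label{eq:frame1}
\|\alpha_Q(\Phi')\|_\cS^2\lesssim M_0^2|S|.
\end{equation}

\textbf{Step 2}: restoring the constants.

Call $Q\in\cS$ \emph{bad} if $Q=S$ or $\alpha_{\widehat Q}(\Phi')>1$. Partition $\cS$ as follows. A bad top forms a singleton. For any other top $S'$, the rule is that $Q$ is not bad and $|s_Q(\Phi')-s_{S'}(\Phi')|\le\frac18$. Every top is then bad, or a child of a bad cube, or a cube at which the slope has moved by more than $\frac18$. By~\eqref{eq:frame1} and~\eqref{eq:jump}, the tops have total measure $\lesssim M_0^2|S|$.

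On a tree whose top $S'$ is not bad, put $\Phi''=\Phi's_{S'}(\Phi')^{-1}$. Then $|s_Q(\Phi'')-I|\le\frac14$. Since no cube $Q$ of this tree is bad, \eqref{eq:M1} gives
\[
[\nabla\Phi'']_{3Q,p}\lesssim N_{\widehat Q}(\Phi')\lesssim\alpha_{\widehat Q}(\Phi')+|s_{\widehat Q}(\Phi')|\le\tfrac52 .
\]
The implicit constants here do not depend on $M_0$. We take $M_0$ larger than the resulting bound, and then choose $\eta$. Thus $\Phi''$ is a $B'$-frame.
\end{proof}

\subsection{A Newton scheme}

\begin{definition}
Let $u\in\W^{1,2}(3R)$. A \emph{$\delta$-approximation} of $u$ on $\cT$ is a partition of $\cT$ into trees $\cS$, each with a solution $w_S$ in $3S$, such that
\[
|s_Q(u-w_S)|\le\delta\quad\text{for all }Q\in\cS,\quad\text{unless $\cS$ is a singleton}.
\]
We write $w_Q=w_S$ for $Q\in\cS$. The \emph{cost} of the approximation is
\[
\sum_\cS\bigl(\delta^2+|s_S(u-w_S)|^2\bigr)|S|+\|\alpha_Q(u-w_Q)\|_\cT^2 .
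\]
\end{definition}

A $\delta$-approximation of cost $E$ satisfies
\begin{equation}\label{eq:cost}
\|\beta_Q(u)\|_\cT^2\le\|N_Q(u-w_Q)\|_\cT^2\lesssim E+\delta^2\sum_{Q\in\cT}|Q|.
\end{equation}
Since trees are finite, we have to show that $\delta$ can be sent to zero at bounded cost. The point of the next lemma is that its constants do not depend on the number $k_1-k_0$ of steps.

\begin{lemma}[Refinement]\label{lem:refine}
There is $\eps_*>0$ with the following property. Let $k_0\le k_1$, let $u\in\W^{1,2}(3R)$, and let $w$ be a solution in $3R$ with $|s_Q(u-w)|\le\delta_{k_0}$ on $\cT$. Let $B$ be elliptic with
\[
\eps:=\|B-A_{k_0}(\nabla w)\|_{\L^\infty(3R)}+\sum_{k_0\le k<k_1}\eps_k\le\eps_* ,
\]
and put $E=\delta_{k_0}^2|R|+\|\alpha_Q(u-w)\|_\cT^2$. Then $u$ has a $\delta_{k_1}$-approximation on $\cT$ of cost $\lesssim E$ such that
\begin{equation}\label{eq:refine}
\|\beta_Q^B(w_Q-w)\|_\cT^2\lesssim\eps^2E,\qquad[\nabla(w_Q-w)]_{3Q}\lesssim\delta_{k_0}\quad(Q\in\cT).
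\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:frames} and keep the solution $w$ on the singletons. Treating the other trees separately, we may assume that $\cT$ carries a $B$-frame $\Phi$. Add $\|B-A_{k_0}(\nabla w)\|_\infty$ to $\eps_{k_0}$. Then~\eqref{eq:L1} and~\eqref{eq:L2} hold for $k=k_0$ and $\xi=\nabla w$ with $B$ in place of $A_{k_0}(\xi)$.

We construct successively finer partitions of $\cT$, indexed by the levels $k=k_0,\dots,k_1$. Each tree of level $k$, with top $S$, carries a solution $w^k$ in $3S$ and a linear map $\Phi^k$ from $\M$ to the $B^k$-solutions in $3S$. At level $k_0$ we take $\cT$, $w$, $\Phi$ and $B^{k_0}=B$. For $k>k_0$ we take $B^k=A_k(\nabla w^k)$. For the cubes $Q$ of such a tree we maintain
\begin{equation}\label{eq:inv}
|s_Q(u-w^k)|\le\delta_k,\qquad[\nabla(\Phi^k-\Phi)]_{3Q}\le C_1\sum_{i=k_0}^{k-1}\eps_i,\qquad[\nabla\Phi^k]_{3Q,p}\le M_1 .
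\end{equation}
The constants are chosen in the order $M_1$, $C_1$, $\eps_*$. For small $\eps_*$, the second bound implies $|s_Q(\Phi^k)-I|\le\frac12$ and $[\nabla\Phi^k]_{3Q}\le M_0+1$.

\textbf{Step 1}: from level $k$ to level $k+1$.

We partition each tree of level $k$ by a stopping rule. Given a new top $S$, put $h^k=s_S(\Phi^k)^{-1}s_S(u-w^k)$, so that $|h^k|\le2\delta_k$. Define the solution $w^{k+1}$ and the $B^{k+1}$-solutions $\Phi^{k+1}$ in $3S$ by
\[
w^{k+1}=w^k+\Phi^kh^k+r^k,\qquad\Phi^{k+1}=\Phi^k+\rho^k,\qquad r^k,\rho^k\in\W_0^{1,2}(3S).
\]
By~\eqref{eq:secant}, $r^k$ solves a linear elliptic system with right-hand side $-\Div F$, where
\[
F=a(\nabla w^k+\nabla\Phi^kh^k)-a(\nabla w^k)-B^k\nabla\Phi^kh^k .
\]
We have $[F]_{3S,p}\lesssim\delta_k$ by~\eqref{eq:E}. Since $2(1+\theta)=p$, we also have $[F]_{3S}\lesssim\eps_k\delta_k$ by~\eqref{eq:L1}. Thus~\eqref{eq:M2} gives
\[
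[\nabla r^k]_{3S}\lesssim\eps_k\delta_k,\qquad[\nabla(w^{k+1}-w^k)]_{3S,p}\lesssim\delta_k .
\]
By~\eqref{eq:M2}, \eqref{eq:L2} and H\"older's inequality,
\[
[\nabla\rho^k]_{3S}\lesssim[B^{k+1}-B^k]_{3S,p/\theta}\,[\nabla\Phi^k]_{3S,p}\lesssim\eps_k .
\]
The stopping rule consists of the two conditions
\begin{enumerate}
\item[(a)] $[\nabla r^k]_{3Q}\le C_1\eps_k\delta_k$ and $[\nabla\rho^k]_{3Q}\le C_1\eps_k$,
\item[(b)] $|s_Q(u-w^{k+1})|\le\delta_{k+1}$.
\end{enumerate}
By~\eqref{eq:stop}, we can choose $C_1$ so that $S$ satisfies (a) and the cubes violating (a) cover at most half of $S$. For small $\eps_*$, the choice of $h^k$ gives
\begin{equation}\label{eq:top}
|s_S(u-w^{k+1})|=|s_S(r^k)|\le\tfrac12\delta_{k+1}.
\end{equation}
So the first two bounds in~\eqref{eq:inv} hold at level $k+1$.

We check the third. If $Q$ is not a top of level $k+1$, then~\eqref{eq:M1} gives
\[
[\nabla\Phi^{k+1}]_{3Q,p}\lesssim[\nabla\Phi^{k+1}]_{3\widehat Q}\le M_0+1 .
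\]
If $Q$ is a top, let $i\le k$ be the last level at which it was not one, or $i=k_0$ if $Q=R$. Then $\Phi^{k+1}-\Phi^i\in\W^{1,2}_0(3Q)$. By~\eqref{eq:M2} and the previous case, or the definition of a frame if $i=k_0$,
\[
[\nabla\Phi^{k+1}]_{3Q,p}\lesssim[\nabla\Phi^i]_{3Q,p}\lesssim M_0+1 .
\]
These two bounds involve neither $C_1$ nor $k$, and they determine $M_1$.

\textbf{Step 2}: counting the tops.

From now on, in an expression indexed by $Q$, the objects $w^k,\Phi^k,h^k,r^k,\rho^k$ are those of the trees that contain $Q$. Let $\mu_k$ be the sum of the measures of the tops of level $k$, and let $V_k=\|\alpha_Q(u-w^k)\|_\cT^2$. A top of level $k+1$ is a top of level $k$, or violates (a), or violates (b). In the last case we use~\eqref{eq:top} and~\eqref{eq:jump}. This gives
\[
\mu_{k+1}\le\mu_k+\tfrac12\mu_{k+1}+4\delta_{k+1}^{-2}V_{k+1},
\]
that is, $\delta_{k+1}^2\mu_{k+1}\le\frac12\delta_k^2\mu_k+8V_{k+1}$. Hence the finite number $X=\max_k\delta_k^2\mu_k$ satisfies
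\begin{equation}\label{eq:X}
X\le\delta_{k_0}^2|R|+16\max_kV_k .
\end{equation}

\textbf{Step 3}: summing the errors.

Fix $k$ and put $\bar h^i=\sum_{l=i}^{k-1}h^l$, so that $|\bar h^i|\le4\delta_i$. Summation by parts shows that, on $3Q$,
\begin{equation}\label{eq:tele}
w^k-w=\Phi\bar h^{k_0}+g^k,\qquad g^k=\sum_{i=k_0}^{k-1}\bigl(r^i+\rho^i\bar h^{i+1}\bigr).
\end{equation}
By (a), $[\nabla g^k]_{3Q}\lesssim\eps\delta_{k_0}$. This proves the second bound in~\eqref{eq:refine}. Lemma~\ref{lem:dorr}, applied to $r^i$ and $\rho^i$ on each tree of level $i+1$, gives
\[
\|\alpha_Q(g^k)\|_\cT\lesssim\sum_i\bigl(\|\alpha_Q(r^i)\|_\cT+\delta_i\|\alpha_Q(\rho^i)\|_\cT\bigr)\lesssim\sum_i\eps_i\delta_i\mu_{i+1}^{1/2}\lesssim\eps X^{1/2}.
\]
It also gives $\|\alpha_Q(\Phi)\|_\cT^2\lesssim|R|$. Thus $V_k\lesssim E+\eps^2X$ by~\eqref{eq:tele}. For small $\eps_*$ we conclude from~\eqref{eq:X} that $X+\max_kV_k\lesssim E$. So level $k_1$ is a $\delta_{k_1}$-approximation of cost $\lesssim E$.

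Finally, subtract from $g^k$ the $B$-solution $\Phi s_Q(\Phi)^{-1}s_Q(g^k)$, which has the same slope at $Q$. We get
\[
\beta_Q^B(w^k-w)=\beta_Q^B(g^k)\lesssim\alpha_Q(g^k)+\eps\delta_{k_0}\alpha_Q(\Phi),
\]
and the first bound in~\eqref{eq:refine} follows.
\end{proof}

\subsection{Removing the smallness condition}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
\textbf{Step 1}: if $k_0\le k_1$ and $u$ has a $\delta_{k_0}$-approximation of cost $E$, then it has a $\delta_{k_1}$-approximation of cost $\lesssim E$.

Singletons are left untouched and the other trees are treated separately. So we may assume that there is a single solution $w$, with $|s_Q(u-w)|\le\delta_{k_0}$ on $\cT$. Choose $K\ge0$ with $\sum_{|k|\ge K}\eps_k\le\eps_*$. By composing at most three refinements, it suffices to consider the cases $k_1\le-K$, $k_0\ge K$ and $-K\le k_0\le k_1\le K$. The first two follow from Lemma~\ref{lem:refine} with $B=A_{k_0}(\nabla w)$.

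In the third case we move from $w$ to $u$ in small steps. Put $J=2^{2K+1}$ and $u^{(i)}=w+\frac iJ(u-w)$, so that $|s_Q(u^{(i+1)}-u^{(i)})|\le\delta_{K+1}$ on $\cT$. The function $u^{(0)}=w$ has a trivial $\delta_{K+1}$-approximation of cost at most $E$. A $\delta_{K+1}$-approximation of $u^{(i)}$ of cost $E_i$ is a $\delta_K$-approximation of $u^{(i+1)}$ of cost $\lesssim E_i+E$. By the second case, $u^{(i+1)}$ has a $\delta_{K+1}$-approximation of cost $\lesssim E_i+E$. After $J$ steps we have a $\delta_{K+1}$-approximation of $u$. It is also a $\delta_{k_1}$-approximation, of cost at most $C_KE$.

\textbf{Step 2}: conclusion.

We may assume that $u$ is not constant. Let $\cT$ be any tree with top $R$, and apply Lemma~\ref{lem:layers} with $c_Q=|s_Q(u)|+[\nabla u]_{3R}$. On each layer $\cS$, the solution $0$ is a $\delta_S$-approximation of $u$. By the maximal theorem and Lemma~\ref{lem:dorr}, the costs add up to $\lesssim\int_{3R}|\nabla u|^2$. Apply Step~1 on each layer, let $k_1\to\infty$ in~\eqref{eq:cost}, and then let $\cT$ exhaust the subcubes of $R$.
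\end{proof}

\section{The reverse estimate}\label{sec:reverse}

For linear operators, the reverse estimate follows by duality. For quasilinear operators we compare with two linearizations, one for small and one for large gradients. For a tree $\cT$ and $f\in\W^{1,2}(3R)$, put
\[
N^*_\cT f=\max_{Q\in\cT}N_Q(f)\ind_Q .
\]
In this section $\|\cdot\|$ is the norm of $\L^2(\R^n)$.

\subsection{Linear systems on trees}

Let $B$ be elliptic. Proposition~\ref{prop:upper} applies to $\beta^B_Q$, with constants depending only on $n,m,\lambda,\Lambda$. Let $F\in\W^{1,2}(\R^n)$, and let $F_j$ and $F_j^*$ be its resolvents for $L_B=-\Div B\nabla$ and for the adjoint on $\R^n$. The resolvent identity gives
\[
\lambda\|\nabla F\|^2\le\sum_j\langle L_B(F_{j+1}-F_j),F\rangle=\tfrac34\sum_j4^{-j}\langle L_BF_j,L_B^*F_{j+1}^*\rangle .
\]
Use the Cauchy--Schwarz inequality, Lemma~\ref{lem:beta}, and Proposition~\ref{prop:upper} for the adjoint. We obtain
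\begin{equation}\label{eq:linlow}
\|\nabla F\|^2\lesssim\sum_Q\beta_Q^B(F)^2|Q|.
\end{equation}
We need a version of this on trees.

\begin{lemma}\label{lem:NS}
Let $f\in\W^{1,2}(3R)$. There is a Lipschitz function $F\in\W^{1,2}(\R^n)$ with
\begin{equation}\label{eq:trunc}
\|\nabla F\|+\|N_Q(f-F)\|_\cT\lesssim\|N^*_\cT f\|,\qquad\|\nabla F\|_\infty\lesssim\|N^*_\cT f\|_\infty .
\end{equation}
Moreover, for every elliptic $B$,
\begin{equation}\label{eq:NS}
\|N^*_\cT f\|^2\approx N_R(f)^2|R|+\|\beta_Q^B(f)\|_\cT^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1}: gluing.

Subtract from $f$ its mean over $3R$ and extend it by zero. Let $\cT^+$ consist of $\cT$ and the ancestors of $R$. Let $y_Q$ be a $B$-solution in $3Q$ for each $Q\in\cT^+$, with $y_Q=0$ if $Q\notin\cT$, and put $b_Q=\ell(Q)^{-1}[f-y_Q]_{3Q}$. Then
\begin{equation}\label{eq:anc}
b_Q\le N_R(f)\ \text{ for }Q\in\cT^+\setminus\cT,\qquad\|b_Q\|^2_{\cT^+\setminus\cT}\le N_R(f)^2|R|.
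\end{equation}

Using the maximum norm on $\R^n$, define the $1$-Lipschitz function
\[
\varrho(x)=\min_{Q\in\cT}\bigl(\ell(Q)+\dist(x,Q)\bigr).
\]
Let $\cW$ be the family of maximal dyadic cubes $W$ with $10\ell(W)\le\inf_W\varrho$. They partition $\R^n$, and $8\ell(W)\le\varrho\le24\ell(W)$ on $5W$. Hence the cubes $5W$ have bounded overlap, and those that meet have comparable size.

Call $P$ \emph{large} if it contains a cube of $\cW$. All cubes of $\cT$ are large. If $P$ is large, then $\varrho\lesssim\ell(P)$ on $3P$, and some $Q'\in\cT$ satisfies $\ell(Q')+\dist(P,Q')\le24\ell(P)$. The ancestor $Q(P)\in\cT^+$ of $Q'$ of sidelength $32\ell(P)$ satisfies $5P\subseteq3Q(P)$. The map $P\mapsto Q(P)$ has bounded multiplicity.

Take a smooth partition of unity $(\varphi_W)$ subordinate to the cubes $2W$, and put
\[
F=\sum_W\varphi_Wy_{Q(W)},\qquad\Sigma=\sum_Wb_{Q(W)}^2|W|.
\]
Only finitely many terms of $F$ are non-zero. By Caccioppoli's inequality for the differences $y_{Q(W)}-y_{Q(W')}$,
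\begin{equation}\label{eq:glue1}
\sum_W\int_{3W}|\nabla(F-y_{Q(W)})|^2\lesssim\Sigma .
\end{equation}
Summing a geometric series, we also find
\begin{equation}\label{eq:glue2}
\sum_{P\text{ large}}N_P(f-F)^2|P|\lesssim\int\frac{|f-F|^2}{\varrho^2}\lesssim\Sigma .
\end{equation}

\textbf{Step 2}: gluing constants.

For $Q\in\cT$, let $y_Q$ be the mean of $f$ over $3Q$, so that $b_Q=N_Q(f)$. If $Q(W)\in\cT$, then $b_{Q(W)}$ is dominated on $W$ by the maximal function of $N^*_\cT f$. Together with~\eqref{eq:anc}, this gives $\Sigma\lesssim\|N^*_\cT f\|^2$. The first bound in~\eqref{eq:trunc} now follows from~\eqref{eq:glue1} and~\eqref{eq:glue2}. The second holds because $|y_{Q(W)}-y_{Q(W')}|\lesssim\ell(W)\sup_Qb_Q$ whenever $2W$ meets $2W'$.

Since $\beta_Q^B(f)\le\beta_Q^B(F)+N_Q(f-F)$, Proposition~\ref{prop:upper} yields the inequality $\gtrsim$ in~\eqref{eq:NS}.

\textbf{Step 3}: gluing best approximations.

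Now choose $y_Q$ with $b_Q\le2\beta_Q^B(f)$ for $Q\in\cT$. Let $Z$ be the right-hand side of~\eqref{eq:NS}, so that $\Sigma\lesssim\|b_Q\|_{\cT^+}^2\lesssim Z$. For large $P$ we have $\beta_P^B(F)\lesssim b_{Q(P)}+N_P(f-F)$. Every other cube lies in some $W\in\cW$, and there we apply Proposition~\ref{prop:upper} to $F-y_{Q(W)}$. By~\eqref{eq:linlow}, \eqref{eq:glue1} and~\eqref{eq:glue2},
\[
\|\nabla F\|^2\lesssim\sum_P\beta_P^B(F)^2|P|\lesssim Z .
\]
By~\eqref{eq:SP} and the maximal theorem, $\|N^*_\cT f\|\lesssim\|\nabla F\|+\|N_Q(f-F)\|_\cT\lesssim Z^{1/2}$.
\end{proof}

\subsection{Small deviations from a solution}

\begin{lemma}\label{lem:small}
There is $\delta_*\in(0,1]$ with the following property. If $u\in\W^{1,2}(3R)$ and $w$ is a solution in $3R$ with $N_Q(u-w)\le\delta_*$ on $\cT$, then
\[
\|N^*_\cT(u-w)\|^2\lesssim N_R(u-w)^2|R|+\|\beta_Q(u)\|_\cT^2 .
\]
\end{lemma}

\begin{proof}
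Put $f=u-w$ and $B=\partial_\xi a(\nabla w)$. We may assume that $N_R(f)>0$. Below, $o(1)$ denotes quantities that tend to zero with $\delta_*$, at a rate depending only on $n,m,\lambda,\Lambda,\omega$. Apply Lemma~\ref{lem:layers} with $c_Q=N_Q(f)$, and fix a layer $\cS$ with $\delta=\delta_S\le2\delta_*$.

Let $F$ be given by~\eqref{eq:trunc} for $\cS$. Then $\|\nabla F\|_\infty\lesssim\delta$ and $\|\nabla F\|^2+\|N_Q(f-F)\|_\cS^2\lesssim\delta^2|S|$. Apply Lemma~\ref{lem:refine} on $\cS$ to the function $w+F$, with $\delta_{k_0}\approx\delta$ and $k_1$ very large. Here $\eps\le2\sum_{k\ge k_0}\eps_k=o(1)$. Using~\eqref{eq:cost}, we obtain solutions $w_Q$ with $[\nabla(w_Q-w)]_{3Q}\lesssim\delta$ and
\begin{equation}\label{eq:small1}
\|N_Q(u-w_Q)\|_\cS^2\lesssim\delta^2|S|,\qquad\|\beta_Q^B(w_Q-w)\|_\cS^2\le o(1)\,\delta^2|S|.
\end{equation}

Let $P$ be a child of $Q\in\cS$, and put $z=v_Q-w_Q$. Then $N_Q(z)\le3N_Q(u-w_Q)\lesssim\delta$. By~\eqref{eq:secant}, $z$ is a $B'$-solution for $B'=\int_0^1\partial_\xi a(\nabla w_Q+\tau\nabla z)\d\tau$. Hence $[\nabla z]_{3P,p}\lesssim N_Q(z)\lesssim\delta$ by~\eqref{eq:M1}. As $\partial_\xi a$ is bounded and uniformly continuous, Chebyshev's inequality gives $[B'-B]_{3P,p/\theta}=o(1)$. Comparing $z$ with the $B$-solution that has the same boundary values on $3P$, we get
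\[
\beta_P^B(z)\lesssim[(B'-B)\nabla z]_{3P}\le o(1)\,N_Q(u-w_Q).
\]
Since $f=(u-v_Q)+z+(w_Q-w)$, it follows that
\[
\beta_P^B(f)\lesssim\beta_Q(u)+o(1)\,N_Q(u-w_Q)+\beta_Q^B(w_Q-w).
\]
Sum over $P$ using~\eqref{eq:small1}, and then over the layers. With $\beta^B_R(f)\le N_R(f)$, this gives
\[
\|\beta_Q^B(f)\|_\cT^2\lesssim N_R(f)^2|R|+\|\beta_Q(u)\|_\cT^2+o(1)\,\|N^*_\cT f\|^2 .
\]
For small $\delta_*$, the last term can be absorbed in~\eqref{eq:NS}.
\end{proof}

\subsection{Large gradients}

\begin{proposition}[Reverse estimate]\label{prop:lower}
For each $\eta>0$ there is $C_\eta$ such that all $u\in\W^{1,2}(3R)$ satisfy
\[
\int_R|\nabla u|^2\le C_\eta\Bigl(N_R(u)^2|R|+\sum_{Q\subseteq R}\beta_Q(u)^2|Q|\Bigr)+\eta\int_{3R}|\nabla u|^2 .
\]
\end{proposition}

\begin{proof}
Let $Z$ denote the expression in parentheses, and let $\cT$ be a tree with top $R$. We may assume that $\eta\le\eps_*$. Implicit constants are independent of $\eta$ and may depend on $\delta_*$.

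\textbf{Step 1}: a partition controlled by $Z$.

If $N_R(u)\le\delta_*$, attach the solution $w_R=0$ to the top $R$, and call its tree $\cS_0$. Otherwise put $\cS_0=\emptyset$. To every other top $S$ attach $w_S=v_S$. Partition $\cT$ by the rule $N_Q(u-w_S)\le\delta_*$, with the convention that a top that violates its own rule forms a singleton. Write $w_Q=w_S$ for $Q\in\cS$. By Lemma~\ref{lem:small}, whose conclusion is trivial for singletons,
\begin{equation}\label{eq:low1}
\sum_\cS\|N^*_\cS(u-w_S)\|^2\lesssim Z .
\end{equation}
If $P$ is a top with parent in $\cS$, then $N_{\widehat P}(u-w_S)\gtrsim\delta_*$, so that $N^*_\cS(u-w_S)\gtrsim\delta_*$ on $P$. Also $|R|\lesssim Z$ if $\cS_0=\emptyset$. Hence
\begin{equation}\label{eq:low2}
\sum_{\cS\ne\cS_0}|S|\lesssim Z .
\end{equation}

\textbf{Step 2}: a partition adapted to $B=A_{-\infty}$.

Choose $k_1\le0$ with $\sum_{k\le k_1}\eps_k\le\eta$, and put $\delta=\delta_{k_1}$. Replacing $a$ by $a_{k_1}$ and using Lemma~\ref{lem:lin}, we find
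\begin{equation}\label{eq:asymp}
|a(\xi+h)-a(\xi)-Bh|\le\eta(|h|+\delta).
\end{equation}
The family $\cT'=\cT\setminus\cS_0$ is a union of trees with disjoint tops. Split these by Lemma~\ref{lem:layers} with $c_Q=\delta+|s_Q(u)|$. On each layer apply Lemma~\ref{lem:refine} with $w=0$, $\delta_{k_0}=\delta_S$, and the present $B$ and $k_1$. Here $\eps\le\eta$. Put
\[
E=\delta^2Z+\int_{3R}|\nabla u|^2 .
\]
By~\eqref{eq:low2}, the maximal theorem and Lemma~\ref{lem:dorr}, we obtain $\delta$-approximations $(\wt w_Q)$ of $u$ on $\cT'$, of total cost $\lesssim E$, such that
\begin{equation}\label{eq:low3}
\|\beta_Q^B(\wt w_Q)\|_{\cT'}^2\lesssim\eta^2E .
\end{equation}

\textbf{Step 3}: comparing the two partitions.

The non-empty intersections of trees from the two partitions of $\cT'$ are trees, and each of their tops $S$ is a top in one of the two partitions. On such a tree, $z=w_Q-\wt w_Q$ does not depend on $Q$, and
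\[
N_S(z)\lesssim\delta_*+\beta_S(u)+\alpha_S(u-\wt w_S)+|s_S(u-\wt w_S)|.
\]
Therefore~\eqref{eq:low2} and the bound on the cost give $\sum_S(N_S(z)+\delta)^2|S|\lesssim E$.

Let $S'$ be a child of $S$. By~\eqref{eq:asymp}, $\Div B\nabla z=\Div F$ with $|F|\le\eta(|\nabla z|+\delta)$. By~\eqref{eq:M1} and~\eqref{eq:M2}, $z$ differs in $3S'$ from a $B$-solution by a function $r$ with $[\nabla r]_{3S'}\lesssim\eta(N_S(z)+\delta)$. Proposition~\ref{prop:upper}, applied to $r$, yields
\begin{equation}\label{eq:low4}
\sum_{Q\in\cT'}\sum_{\widehat P=Q}\beta_P^B(w_Q-\wt w_Q)^2|P|\lesssim\eta^2E .
\end{equation}

\textbf{Step 4}: conclusion.

Let $P\in\cT$ have parent $Q\in\cT$. If $Q\in\cT'$, write $u=(u-w_Q)+(w_Q-\wt w_Q)+\wt w_Q$. If $Q\in\cS_0$, then $u=u-w_Q$. By~\eqref{eq:NS} on each tree of Step~1 and by~\eqref{eq:low1}, we have $\|\beta_Q^B(u-w_Q)\|_\cT^2\lesssim Z$. Together with~\eqref{eq:low3}, \eqref{eq:low4} and~\eqref{eq:NS} on $\cT$, this gives
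\[
\|N^*_\cT u\|^2\lesssim N_R(u)^2|R|+\|\beta_Q^B(u)\|_\cT^2\lesssim Z+\eta^2E .
\]
At a Lebesgue point $x$ of $\nabla u$, the numbers $N_Q(u)$ tend to a dimensional multiple of $|\nabla u(x)|$ as $Q$ shrinks to $x$. Let $\cT$ exhaust the subcubes of $R$ and rename $\eta$.
\end{proof}

\section{Proof of the square root estimate}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove
\begin{equation}\label{eq:QE}\tag{QE}
\cQ(u)\approx\|Tu\|^2\qquad(u\in V).
\end{equation}
Indeed, suppose that~\eqref{eq:QE} holds, and let $u\in H$ with $\cQ(u)<\infty$. Then $u_j\to u$ in $H$ and $\|Tu_j\|^2\lesssim\cQ(u)$ by~\eqref{eq:K2}, so that $u\in V$. The theorem then follows from Proposition~\ref{prop:qe}.

\textbf{Step 1}: the case $D=\R^n$.

Sum Propositions~\ref{prop:upper} and~\ref{prop:lower} over all $R$ of sidelength $2^J$, and let $J\to\infty$. As $\sum_RN_R(u)^2|R|\lesssim4^{-J}\|u\|^2$, a small choice of $\eta$ gives $\sum_Q\beta_Q(u)^2|Q|\approx\|\nabla u\|^2$. Now use Lemma~\ref{lem:beta}.

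\textbf{Step 2}: the upper bound for $D\ne\R^n$.

Let $\bar u\in\W^{1,2}(\R^n)$ be the extension of $u$, and let $\bar u_j$ and $\bar e_j$ refer to the operator $-\Div a(\nabla\,\cdot\,)$ on $\R^n$. For $j\ge0$, put $\Sigma_j=\{x:\dist(x,\partial D)\le10\sqrt n\,2^{-j}\}$. If $\ell(Q)=2^{-j}$, Caccioppoli's inequality gives
\[
[\nabla\bar u_j]_Q\lesssim N_Q(\bar u)+2^j[\bar u-\bar u_j]_{3Q}.
\]
By porosity, the cubes of sidelength $2^{-j}$ that meet $\Sigma_j$, for all $j\ge0$ together, can be assigned nearby balls of comparable size with bounded overlap. Hence~\eqref{eq:SP}, the maximal theorem and Step~1 yield
\begin{equation}\label{eq:strip}
\sum_{j\ge0}\int_{\Sigma_j}|\nabla\bar u_j|^2\lesssim\|Tu\|^2 .
\end{equation}

Let $v=\bar u_j|_D$. Then $\|Tv\|\lesssim\|Tu\|$, by~\eqref{eq:K} on $\R^n$ with $\bar u$ as the comparison function. Take a cutoff function $\chi$ that vanishes outside $D$ and near $\partial D$, equals $1$ on $D\setminus\Sigma_j$, and satisfies $|\nabla\chi|\lesssim2^j$. For $\varphi\in V$,
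\[
\langle Lv,\varphi\rangle=4^j\int_D(u-v)\cdot\chi\varphi+\int_Da(\nabla v)\cdot\nabla\bigl((1-\chi)\varphi\bigr)+\int_\Gamma b(\gamma v)\cdot\gamma\varphi\d\sigma .
\]
By H\"older's inequality and Assumption~D(iii),
\[
\operatorname{res}_j(v)\lesssim\bar e_j+\|\nabla\bar u_j\|_{\L^2(\Sigma_j)}+2^{-(1-\kappa)j}\|Tu\|.
\]
Now~\eqref{eq:K} and~\eqref{eq:strip} give
\begin{equation}\label{eq:strip2}
\sum_{j\ge0}e_j^2+\sum_{j\ge0}\int_{\Sigma_j\cap D}|\nabla u_j|^2\lesssim\|Tu\|^2 .
\end{equation}
For $j<0$ we use $e_j\lesssim2^j\|u\|$.

\textbf{Step 3}: the lower bound for $D\ne\R^n$.

By~\eqref{eq:G}, $\lambda\|u_0\|^2\le\langle Lu_0,u_0\rangle\le e_0\|u_0\|$. Hence $\|u\|\lesssim e_0$. Let $W$ run through the maximal dyadic cubes with $\ell(W)\le1$ and $5W\subseteq D$. They cover $D$, and the cubes $3W$ have bounded overlap. By Proposition~\ref{prop:lower} with small $\eta$ and Lemma~\ref{lem:beta},
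\begin{equation}\label{eq:whitney}
\|Tu\|^2\lesssim\cQ(u)+\sum_WN_W(u)^2|W|.
\end{equation}
For $j\ge1$, let $G_j$ be the union of the cubes $3W$ with $\ell(W)=2^{-j}$. These sets have bounded overlap, and $G_j\subseteq\Sigma_j\cap D$. Let $l\ge1$. If $\ell(W)=2^{-j}$, we compare $u$ with $u_{j-l}$ when $j\ge l$, and with $0$ otherwise. This gives
\[
\sum_WN_W(u)^2|W|\lesssim4^l\cQ(u)+\sum_{i\ge0}\int_{G_{i+l}}|\nabla u_i|^2 .
\]
Average over $l=1,\dots,J$. By~\eqref{eq:strip2}, the right-hand side becomes $\lesssim4^J\cQ(u)+J^{-1}\|Tu\|^2$. For large $J$, the last term is absorbed in~\eqref{eq:whitney}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
Let $f_j$ and $e_j$ refer to $f$. Suppose first that $u'\in\L^2(0,\infty;H)$. For almost every $t\approx4^{-j}$, inequality~\eqref{eq:K} with $v=u(t)$ gives
\[
e_j\lesssim t^{-1/2}\int_0^t\|u'(s)\|\d s+t^{1/2}\|u'(t)\|.
\]
By Hardy's inequality, $\cQ(f)\lesssim\int_0^\infty\|u'\|^2$.

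Conversely, the flow is a contraction on $H$, and in time $h$ it moves $f_j$ by at most $h\|Lf_j\|$. Hence $\|u(h)-f\|\lesssim2^{-j}e_j$ for $h\approx4^{-j}$. For $y=u(\cdot+h)-u$, the energy estimate gives $\int_0^\infty\|y\|_{(1)}^2+\|y'\|_{(-1)}^2\d t\lesssim\|y(0)\|^2$. Interpolation yields $\int_0^\infty\|y(t+h)-y(t)\|^2\d t\lesssim h\|y(0)\|^2$. Therefore
\[
\int_0^\infty\!\!\int_0^\infty\|u(t+2h)-2u(t+h)+u(t)\|^2\d t\,\frac{\mathrm dh}{h^3}\lesssim\int_0^\infty\|u(h)-f\|^2\,\frac{\mathrm dh}{h^2}\lesssim\cQ(f).
\]
Since $u$ is bounded in $H$, the left-hand side is comparable to $\int_0^\infty\|u'\|^2$, by the characterization of $\dot{\W}^{1,2}$ through second differences. Now use Theorem~\ref{thm:main} and Proposition~\ref{prop:qe}. For the bound on $\|Tu(t)\|$, apply the result with initial value $u(t)$.
\end{proof}

\section{A counterexample}\label{sec:counter}

The example is a triangular system. The first $m-1$ components solve Laplace's equation, and their derivative, which imitates a random walk, drives the last component through a random Lipschitz function. In this section constants depend only on $n$, $m$ and $q$. Choose $m\ge4$ and $\mu$ with
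\[
\frac2{m-3}+\frac1q<\mu<1 .
\]
Let $K$ be a large integer and $N=4^K$. For $t=1,\dots,N$, let $\sigma_t\in\{\pm1\}$ and $\tau_t\in\{\pm1\}^{m-1}$ be independent and uniformly distributed. Put $X_t=\tau_1+\dots+\tau_t$.

\begin{lemma}\label{lem:random}
There is a smooth function $G\colon\R^{m-1}\to\R$, depending on the signs $(\sigma_t,\tau_t)_t$, with $G(0)=0$, $|G|\lesssim N$ and $|\nabla^kG|\le C_kK^{2/(m-3)}$ for $k\ge1$, such that
\[
\sum_{t=1}^N\bigl(\Ex[\sigma_tG(X_t)]\bigr)^2\gtrsim NK^2 .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1}: a likely event.

Put $\kappa(s)=\log_+\bigl(N/(1+|s|)\bigr)$ and $\phi(s)=\sum_{i=1}^N\kappa(s-i)\sigma_i$. Direct summation gives
\[
|\phi|\le2N,\qquad\sum_i\kappa(i)^2\lesssim N,\qquad\sum_i|\kappa(s-i)-\kappa(s'-i)|^2\lesssim|s-s'|.
\]
By Khintchine's inequality and Kolmogorov's chaining argument, every moment of $r^{-1/2}\max_{|s-t|\le2r}|\phi(s)-\phi(t)|$ is bounded independently of $r$, $t$ and $N$. In particular $\Ex\max_s\phi(s)^2\lesssim N$.

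Next, let $\varrho\ge1$ and let the walk continue forever. The expected number of times $s\ge r$ with $|X_s|\le2\varrho$ is $\lesssim\varrho^{m-1}r^{-(m-3)/2}$. Once the walk is in the ball of radius $\varrho$, its expected time in the ball of radius $2\varrho$ is $\gtrsim\varrho^2$. So it visits the smaller ball at some time $s\ge r$ with probability $\lesssim(\varrho/\sqrt r)^{m-3}$.

Fix $t$. For $1\le\vartheta\le\sqrt r$, it follows that each of the events
\[
\max_{|s-t|\le2r}|\phi(s)-\phi(t)|>\vartheta\sqrt r,\qquad\min_{|s-t|\ge r}|X_s-X_t|\le\sqrt r/\vartheta
\]
has probability $\lesssim\vartheta^{-(m-3)}$. Let $\vartheta$ be a large multiple of $K^{1/(m-3)}$, and put $M=4\vartheta^2$. Take the union over the $K+1$ dyadic values $r\in[\sqrt N,N]$. For large $K$, we find that with probability at least $\frac34$,
\begin{equation}\label{eq:event}
M\bigl(|X_s-X_t|-2\bigr)>|\phi(s)-\phi(t)|\qquad\text{whenever }|s-t|\ge\sqrt N .
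\end{equation}
Conditionally on $\sigma_t=1$, the probability is at least $\frac12$.

\textbf{Step 2}: the function.

Define the $M$-Lipschitz function
\[
g(\zeta)=\min\Bigl\{3N,\ \min_{1\le s\le N}\bigl(\phi(s)+M|\zeta-X_s|\bigr)\Bigr\}.
\]
Let $G_0$ be its mollification with a non-negative kernel supported in the unit ball, and put $G=G_0-G_0(0)$. This function has the required bounds.

Fix $t$ and all signs except $\sigma_t$, and indicate the value of $\sigma_t$ by a superscript. Let $|\zeta-X_t|\le1$. As $M\le N$, the truncation at $3N$ has no effect at $\zeta$. If $s$ is a minimizer for $g^+(\zeta)$, then
\[
g^+(\zeta)-g^-(\zeta)\ge\phi^+(s)-\phi^-(s)=2\kappa(s-t)\ge0 .
\]
Moreover $\phi^+(s)+M|\zeta-X_s|\le\phi^+(t)+M$. So if~\eqref{eq:event} holds for $\phi^+$, then $|s-t|<\sqrt N$ and $\kappa(s-t)\gtrsim K$. Consequently,
\[
\Ex[\sigma_tG_0(X_t)]=\tfrac12\Ex[G_0^+(X_t)-G_0^-(X_t)]\gtrsim K .
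\]
On the other hand, $|G_0(0)|\lesssim\max_s|\phi(s)|+M$. By Bessel's inequality, $\sum_t(\Ex[\sigma_tG_0(0)])^2\lesssim N$, which is negligible for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
\textbf{Step 1}: a building block.

Realize the signs as $1$-periodic Rademacher functions of $x_1$, in the order $\tau_1,\sigma_1,\tau_2,\sigma_2,\dots$, with large gaps between the binary digits used. Define $j_t$ so that $\sigma_t$ is $1$ on the left half and $-1$ on the right half of each dyadic interval of length $2^{-j_t}$. Now $G=G(x_1,\zeta)$.

Let $Q_0=[0,1)^n$, and let $\zeta\in\R^{m-1}$ consist of the first $m-1$ entries of the first column of $\xi\in\M$. Put
\[
a(x,\xi)=\xi+K^{-\mu}\ind_{Q_0}(x)\,G(x_1,\zeta)\,E_{m1},
\]
where $E_{m1}$ is the matrix unit in position $(m,1)$. The nonlinear term has Lipschitz constant $\lesssim K^{2/(m-3)-\mu}$. Moreover, $\omega(\delta)\lesssim K^{2/(m-3)-\mu}\min(\delta^2,\delta,N)$, so that
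\begin{equation}\label{eq:besov}
\Bigl(\int_0^\infty\Bigl(\frac{\omega(\delta)}\delta\Bigr)^q\,\frac{\mathrm d\delta}\delta\Bigr)^{1/q}\lesssim K^{\frac2{m-3}+\frac1q-\mu}.
\end{equation}
Let $\chi\in\mathrm C_c^\infty(3Q_0)$ equal $1$ on $Q_0$. Put $v(x)=\chi(x)\int_0^{x_1}X_N$ and $u=(v,0)$. Then $\|u\|_{\W^{1,2}}^2\lesssim N$.

\textbf{Step 2}: the quadratic expression is large.

Let $P_j=(1-4^{-j}\Delta)^{-1}$, and let $E_j$ be the average over dyadic cubes of sidelength $2^{-j}$. The argument of Lemma~\ref{lem:dorr} gives the standard estimate
\begin{equation}\label{eq:PE}
\sum_j\|(P_j-E_j)F\|^2\lesssim\|F\|^2 .
\end{equation}
The resolvent has the form $u_j=(P_jv,w_j)$, where
\[
(4^j-\Delta)w_j=K^{-\mu}\,\partial_1\bigl(\ind_{Q_0}G(x_1,P_j\partial_1v)\bigr).
\]
Let $\psi$ be the periodic extension of a function in $\mathrm C_c^\infty((0,1)^n)$ with $\int\psi(\frac12,x')\d x'=\frac12$, the integral being over one period. For $j=j_t$, test the equation with $\Psi=2^{-j}\psi(2^j\cdot)\ind_{Q_0}$. Since $E_j\partial_1v=X_t$ on $Q_0$, we obtain
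\[
K^{-\mu}\Bigl|\int_{Q_0}G(x_1,X_t)\,\partial_1\Psi\Bigr|\lesssim2^j\|w_j\|_{\L^2(Q_0)}+\|(P_j-E_j)\partial_1v\|_{\L^2(Q_0)}.
\]
The mean of $\partial_1\Psi$ over each half, in the $x_1$-direction, of a dyadic subcube of $Q_0$ of sidelength $2^{-j}$ equals the value of $\sigma_t$ there. Within such a half, $G(x_1,X_t)$ depends only on digits beyond the next gap. Hence the integral on the left tends to $\Ex[\sigma_tG(X_t)]$ as the gaps grow. For sufficiently large gaps, Lemma~\ref{lem:random} gives
\begin{equation}\label{eq:block}
K^{2-2\mu}N|Q_0|\lesssim\sum_j\int_{Q_0}4^j|u-u_j|^2+|(P_j-E_j)\partial_1v|^2 .
\end{equation}
This argument used only the values of $a$ and $u$ on $Q_0$, and the fact that the first $m-1$ equations are Laplace's equation everywhere.

\textbf{Step 3}: assembling the blocks.

For $i\ge i_0$, let $K_i=2^i$ and $N_i=4^{K_i}$. Choose dyadic cubes $Q_i$ with disjoint triples and with $|Q_i|\approx K_i^{2\mu-2}/N_i$. Move the block with parameter $K_i$ to $Q_i$ by a translation and a dilation that preserves gradients. Let $a(x,\xi)=\xi$ outside these cubes, and let $u$ be the sum of the rescaled functions.

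For large $i_0$, the field $a$ satisfies~\eqref{eq:E}. Its derivatives in $\xi$ are bounded, and the bounds~\eqref{eq:besov} are summable in $i$. Also $\|u\|^2_{\W^{1,2}}\lesssim\sum_iK_i^{2\mu-2}<\infty$. On each $Q_i$, the left-hand side of~\eqref{eq:block} is comparable to $1$. Summing over $i$ and using~\eqref{eq:PE}, we find $\cQ(u)=\infty$. By Proposition~\ref{prop:qe}, $u\notin\dom(\sqrt L)$.
\end{proof}

\begin{remark}
In this example the integral in~\eqref{eq:B} diverges only at infinity. Convergence at zero cannot be dropped either. Replace $G(x_1,\zeta)$ by $N^{-1}G(x_1,N\zeta)$ and $u$ by $u/N$, and use about $N_iK_i^{2\mu-2}$ well separated unit cubes for the $i$-th block. The same proof then gives a counterexample in which $a(x,\xi)-\xi$ is bounded.
\end{remark}

\end{document}
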